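\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\Int{Int}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\PGL{PGL}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\def\bG{\mathbf G}
\def\bB{\mathbf B}
\def\bP{\mathbf P}
\def\bT{\mathbf T}
\def\bU{\mathbf U}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\hot{\mathbin{\widehat\otimes}}
\def\gen#1{\langle #1\rangle}

\begin{document}

\title{Hilbert's fifth problem for semisimple group diamonds}
\author{Claude}
\date{Autonomous unpublished manuscript}
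\maketitle

\begin{abstract}
Banach-Colmez spaces are commutative groups in the category of diamonds,
and most of them are not analytic varieties. We show that semisimple
groups behave in the opposite way. A connected, smooth, partially proper
group diamond which is semisimple and has a maximal quasi-compact open
subgroup is a product of simple algebraic groups over untilts of the base
field. No analytic function, tangent space or linear representation is
assumed to exist. In particular, the groups of a given Dynkin type are
classified by the closed points of the Fargues-Fontaine curve, together
with one point of characteristic~$p$.
\end{abstract}

\section*{Introduction}

Banach-Colmez spaces~\cite{Col} reduce the ``weakly admissible implies
admissible'' theorem to a count of dimensions. Plût~\cite{Plu} studies
them as group objects in a geometry wider than rigid analytic geometry.
That role is now played by diamonds~\cite{Sch}, among which one finds many
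new groups: the spaces $(B^+_{\mathrm{cris}})^{\varphi^h=p^d}$, the
quotient $\mathbb C_p/\mathbb Q_p$, the automorphism groups of vector
bundles on the Fargues-Fontaine curve. This raises the analogue of
Hilbert's fifth problem. Which groups exist in this geometry, and when
does a group law force an analytic structure? Answers are known in several
neighbouring situations:
\begin{itemize}
\item Gleason, Montgomery and Zippin~\cite{MZ} characterised real Lie
groups among topological groups, and Lazard~\cite{Laz} did the same for
$p$-adic Lie groups;
\item Plût~\cite{Plu} and Le Bras~\cite{LB} classified Banach-Colmez
spaces by slopes, and Fargues~\cite{Far} and Gerth~\cite{Ger} described
the related analytic $p$-divisible groups, all of which are commutative;
\item Berkovich~\cite{Ber} and Rémy, Thuillier and Werner~\cite{RTW}
described bounded subgroups of a given reductive group by their Shilov
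points;
\item Coulembier and Williamson~\cite{CW} classified perfect reductive
group schemes;
\item Hrushovski and Rideau-Kikuchi~\cite{HR} analysed groups definable in
valued fields through homomorphisms to groups over the residue field.
\end{itemize}
The last of these is nearest to our method. A group diamond, however, is
not given by algebraic formulas, and the field over which it might be
algebraic has to be found.

Let $C$ be an algebraically closed perfectoid field of
characteristic~$p$. We call a group diamond over $C$ \emph{semisimple} if
no non-trivial commutative subgroup is normalised by an open subgroup.
This substitute for the semisimplicity of a Lie algebra is borrowed from
the theory of totally disconnected groups~\cite{CRW}. Our main result
(Theorem~\ref{thm:main}) holds for every~$p$. In it, semisimplicity and
maximality are required to persist after extension of~$C$.
\begin{quote}\itshape
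A connected, partially proper, cohomologically smooth group diamond $G$
over $C$ is semisimple and has a maximal quasi-compact open subgroup if,
and only if,
\[ G\simeq \bG_1^\diamond\times\dots\times\bG_n^\diamond, \]
where each $\bG_i$ is a simple adjoint algebraic group over an untilt
$C^{\sharp_i}$ of~$C$.
\end{quote}
The untilts may differ from one another and may have characteristic~$p$.
They are determined by $G$ up to Frobenius, so that the closed points of
the Fargues-Fontaine curve are recovered from group theory
(Corollary~\ref{cor:curve}). In the language of the slope filtration, the
only Banach-Colmez spaces occurring as Lie algebras of such groups have
slope~$\infty$.

We first attach to a compact group diamond a generic point and an
algebraic group over the residue field, its \emph{reduction}
(Prop.~\ref{prop:red}). This part adapts ideas from stable group
theory~\cite{New,BY,HR}. We then prove a rigidity theorem for compact
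groups with semisimple reduction (Theorem~\ref{thm:rigid}). The central
step is that root subgroups lift from the reduction, and that each lift is
a ring receiving Fontaine's map~$\theta$; the kernel of $\theta$ provides
the untilt. Finally we show that a maximal quasi-compact open subgroup has
semisimple reduction (Prop.~\ref{prop:max}), and pass from this subgroup
to~$G$.

The hypothesis on maximal subgroups is needed: the open polydisc of
elements of $\PGL_2$ congruent to $1$ satisfies all the others. We do not
solve the local form of the problem. In particular, we do not know whether
a semisimple group without a maximal quasi-compact open subgroup is always
locally algebraic.

\section{Compact group diamonds}

\subsection{Points and independence}

All diamonds are over $\Spa(C,\cO_C)$. An \emph{extension} of $C$ is a
complete algebraically closed valued extension~$L$. We write $\tilde L$
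for its residue field and $\fa_r=\{x\in L:|x|\le r\}$. An untilt $\sharp$
of $C$, possibly of characteristic $p$, gives an untilt $L^\sharp$ of each
extension and a multiplicative surjection $x\mapsto x^\sharp$ from $L$
to~$L^\sharp$.

We say that $C$ is \emph{large} if it is spherically complete and
$|C^\times|=\mathbb R_{>0}$. Every $C$ has a large extension. Until
\S\ref{ss:main} we assume that $C$ is large, and we fix a lift of
$k=\tilde C$ to~$\cO_C$. Every finite-dimensional normed $C$-vector space
then has an orthonormal basis. In particular $\tilde L=k$ implies $L=C$.

A \emph{point} of a diamond $X$ is an element of $X(L)=X(L,\cO_L)$ for
some extension~$L$. When asserting that a point exists we allow $L$ to
grow. Equivalently, one may work in a universal domain, on whose points
all the surjections under consideration are surjective. We freely
enlarge $C$ so that a given set of points becomes $C$-rational.

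\begin{df}
A diamond $X$ is \emph{compact} if it is spatial, proper and of finite
$\mathrm{dim.trg}$. Its Berkovich space $M(X)$ is the set of its rank one
points, with the compact Hausdorff quotient topology. The \emph{type} of a
point of $X$ is its image in~$M(X)$.
\end{df}

We use the following facts from~\cite[\S\S11--13, 18, 21]{Sch}. Closed
subsets of $M(X)$ correspond to compact subdiamonds of~$X$. A morphism of
compact diamonds which is bijective on points is an isomorphism; hence a
map on points with closed graph is a morphism. Each $X$ has a
quasi-pro-étale cover by a strictly totally disconnected perfectoid space.
Finally, each $x\in M(X)$ defines a subdiamond $\Spa(L_x)/\Gamma_x$, where
$L_x$ is an extension of $C$ and $\Gamma_x$ is profinite.

Put $\kappa(x)=\tilde L_x^{\Gamma_x}$. This is a perfect field of finite
transcendence degree over $k$, with algebraic closure~$\tilde L_x$. A
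point $a\in X(L)$ of type $x$ embeds it as a subfield $\kappa(a)$
of~$\tilde L$. Call a rule \emph{natural} if it commutes with embeddings
of extensions of~$C$. A natural rule sending each $a\in X(L)$ of type $x$
to an $\tilde L$-point of a $k$-scheme is the same thing as a
$\kappa(x)$-point of that scheme.

\begin{df}
Two $L$-points $a,b$ are \emph{independent} if $\kappa(a)$ and $\kappa(b)$
are algebraically independent over~$k$. Independence from a subextension
$L'\subset L$ is defined likewise, using~$\tilde L'$.
\end{df}

\begin{lem}\label{lem:ind}
Let $X$ and $Y$ be compact.
\begin{enumerate}
\item There exist independent points of any given types $x,y$. The type
$x\otimes y$ of such a pair depends only on $x$ and $y$, and
$\kappa(x\otimes y)=\Frac(\kappa(x)\otimes_k\kappa(y))$.
\item The map $\otimes:M(X)\times M(Y)\to M(X\times Y)$ is separately
continuous.
\item For sequences $a_i\in X(L)$ and $b_j\in Y(L)$, the two iterated
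limits of the types of $(a_i,b_j)$ along ultrafilters coincide.
\item Let $g$ be defined over $L'$, let $b$ be independent of $L'$, and
let $\phi$ be a morphism. If $\phi(g,b)$ is independent of $g$, then it is
independent of~$L'$.
\end{enumerate}
\end{lem}

\begin{proof}
By the existence of orthonormal bases, the tensor norm on
$L_x\otimes_CL_y$ has reduction $\tilde L_x\otimes_k\tilde L_y$. This ring
is a domain, so the norm is multiplicative. Conversely, two embeddings
with independent residue fields induce the tensor norm. This gives~(i).

On an affinoid cover $\Spa R$ of $X$ we have
$|\sum f_i\otimes e_i|(x\otimes y)=\max|f_i(x)|$ for $f_i\in R$ and
orthonormal $e_i\in L_y$, whence~(ii). For (iii), take $L$ large. Over $L$
the type of $(a_i,b_j)$ is the tensor product of the two types, so (ii)
applies. Part (iv) is the transitivity of algebraic independence.
\end{proof}

For $L$ large, let $x_L\in M(X_L)$ be the type over $L$ of a point of type
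$x$ independent of~$L$. As above, $x\mapsto x_L$ is continuous and
commutes with~$\otimes$.

A diamond may have no non-constant functions, so we use approximate ones.
An \emph{$r$-function} is a section of the v-sheaf quotient of $\cO$ by
the functions of absolute value~$<r$. On an affinoid perfectoid space it
is represented by a function, because $\cO^+$ is almost
acyclic~\cite[\S8]{Sch}. If $f$ is an $r$-function on $X$, then
$\max(|f|,r)$ is continuous on~$M(X)$. Let $A(X)$ be the $k$-algebra of
$1$-functions bounded by~$1$. Their values at $L$-points lie
in~$\tilde L$.

\begin{lem}\label{lem:fun}
\begin{enumerate}
\item An $r$-function on a closed subset $Z\subset X$ comes from an
$r'$-function, with $r'<r$, on a closed neighbourhood of~$Z$.
\item We have $A(X\times X')=A(X)\otimes_kA(X')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $Y\to X$ be a strictly totally disconnected cover. The preimage of
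$Z$ is an intersection of open and closed subsets of $Y$, so the section
is represented there by a function $f$ on~$Y$. The continuous function
$|f(y)-f(y')|$ on $M(Y\times_XY)$ is $<r$ over~$Z$. By compactness it is
$<r'$ over a neighbourhood of $Z$, for some $r'<r$.

(ii) Choose affinoid perfectoid covers $\Spa R$ and $\Spa R'$. Orthonormal
bases show that $R\hot R'$ has reduction $\tilde R\otimes_k\tilde R'$.
Write an element of $A(X\times X')$ as $\sum f_i\otimes f_i'$ in this
ring, with both families linearly independent. The values of $f_i$ then
depend only on the image point in $X$, so $f_i$ descends; and likewise
for~$f_i'$.
\end{proof}

Thus an identity between elements of $A(Z)$ holds, for their extensions,
modulo some $\fa_r$ with $r<1$ on a neighbourhood of~$Z$. If $D$ is a
compact group, then $A(D)$ is a Hopf algebra. Each of its elements is
therefore a matrix coefficient of a homomorphism
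$D(L)\to\GL_n(\tilde L)$ with entries in~$A(D)$.

\subsection{Generic points}

Let $D$ be a compact group. For $x,y\in M(D)$, let $x*y$ be the type of
$ab$, where $a,b$ are independent of types~$x,y$. This law is associative
and separately continuous. The next statement is modelled on a theorem of
Newelski on stable groups~\cite{New}.

\begin{prop}\label{prop:idem}
\begin{enumerate}
\item Let $e*e=e$. Let $D_e$ be the set of points $g$ such that, for $b$
of type $e$ and independent of $g$, the point $gb$ is also of type $e$ and
independent of~$g$. Then $e$ is stable under inversion, and $D_e$ is a
closed subgroup, consisting of all products of two points of type~$e$.
\item Let $S\subset M(D)$ be non-empty, closed, and stable under $*$ and
inversion. Then $S$ contains an idempotent $e$ such that $a^{-1}a'\in D_e$
whenever $a,a'$ have the same type and this type lies in~$S$.
\end{enumerate}
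\end{prop}

\begin{proof}
(i) Let $a_1,a_2,\dots$ be independent of type $e$, and
$b_i=a_1\cdots a_i$. All the pairs $(b_i,b_j)$ with $i<j$ have the same
type. By Lemma~\ref{lem:ind}(iii) this is also the type of $(b_j,b_i)$.
Hence, for $a,b$ independent of type $e$, the pairs $(a,ab)$ and $(ab,a)$
have the same type, and so do $(a,b)$ and $(ab,b^{-1})$. Thus $b^{-1}$ has
type $e$ and $ab$ is independent of~$b$. By inversion, $ab$ is also
independent of~$a$. So $D_e$ contains the points of type~$e$.

By Lemma~\ref{lem:ind}(iv), $D_e$ is a subgroup. Each $g\in D_e$ equals
$(gb)b^{-1}$, so $D_e$ is the image of a closed subset of $D\times D$.

(ii) By Ellis' lemma, a minimal closed left ideal of $S$ contains an
idempotent~$e$. For $x\in S$ the ideal $S*x*e$ contains $e$, so
$e*x'*x*e=e$ for some $x'\in S$. Let $a,a'$ have type $x$, and choose $c$
of type $x'$ independent of both. The relation shows that $ca$ and $ca'$
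lie in $D_e$, and the claim follows.
\end{proof}

\begin{df}
A compact group $D$ is \emph{irreducible} if $D=D_e$ for some
idempotent~$e$. This $e$ is unique, and the points of type $e$ are called
\emph{generic}.
\end{df}

Irreducibility is preserved by extension of $C$, with generic type~$e_L$.
We write $\gen Y$ for the smallest closed subgroup containing $Y$, and
$[P,Q]$ for the smallest closed subgroup containing the commutators
$[a,b]=aba^{-1}b^{-1}$ with $a\in P$, $b\in Q$.

\begin{cor}\label{cor:comp}
Let $D$, $P$, $Q$ be closed subgroups of a compact group, with $P$
irreducible.
\begin{enumerate}
\item The points $a^{-1}a'$, where $a,a'\in D$ have the same type, form a
closed normal subgroup~$D^0$. It is the largest irreducible subgroup
of~$D$.
\item The formation of $D^0$ and of $\gen Y$ commutes with extension
of~$C$.
\item If $P$ normalises $D$, then it acts trivially on $D/D^0$.
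\item The group $[P,Q]$ is irreducible and normalised by $P$ and~$Q$.
\end{enumerate}
\end{cor}

\begin{proof}
Proposition~\ref{prop:idem} with $S=M(D)$ shows that $D^0$ is an
irreducible subgroup, and it contains every other one. The group $(D^0)_L$
is irreducible, and points with the same type over $L$ have the same type
over~$C$. Hence $(D^0)_L=(D_L)^0$, and so $D^0$ is normal.

Let $E$ be a closed subgroup over $L$ containing~$Y_L$. Apply
Proposition~\ref{prop:idem}(ii) to $S=\{x:x_L\in M(E)\}$. The resulting
irreducible group lies in $E$, because its generic type over $L$ does.
Hence \emph{every} point with type in $S$ lies in~$E$. So $S$ defines the
largest closed subset of $E$ that is defined over~$C$. It is a subgroup
containing $Y$, which proves~(ii).

For (iii), let $a\in P$ and $d\in D$, and let $b\in P$ be generic and
independent of~$(a,d)$. Then $(b,d)$ and $(ba,d)$ have the same type.
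Hence $bdb^{-1}\equiv bada^{-1}b^{-1}$ modulo~$D^0$, as required.

For (iv), put $D=[P,Q]$. The identity $[ab,q]=a[b,q]a^{-1}[a,q]$ and (ii)
show that $P$ normalises $D$, and likewise so does~$Q$. By (iii),
$a\mapsto[a,q]$ is an antihomomorphism modulo~$D^0$. With $b$ generic and
independent of $(a,q)$, it takes the same value at $b$ and at~$ba$. It is
therefore trivial, and $D=D^0$.
\end{proof}

\subsection{The reduction of an irreducible group}

By a \emph{$k$-group} we mean a projective limit, along isogenies, of
perfections of smooth connected algebraic groups over~$k$. The usual
structure theory applies to these. We use Weil's group chunk theorem in
the following form, due to Hrushovski; see~\cite[\S3]{HR}. Let $\kappa/k$
be a perfect field of finite transcendence degree. Suppose that
independent generic points $a,b$ of $\Spec\kappa$ have an associative
product $ab$, again generic, and that each of $a,b,ab$ is rational over
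the other two. Then this is the generic law of a $k$-group with function
field~$\kappa$.

\begin{prop}\label{prop:red}
Let $D$ be irreducible with generic type~$\eta$. There are a $k$-group
$\bar D$ with function field $\kappa(\eta)$ and a natural surjective
homomorphism $g\mapsto\bar g$, from $D(L)$ to $\bar D(\tilde L)$, with the
following properties.
\begin{enumerate}
\item A point $g$ is generic if, and only if, $\bar g$ is generic. In
particular, a closed subgroup containing a point with generic reduction is
equal to~$D$.
\item Every natural homomorphism $D(L)\to\bB(\tilde L)$, with $\bB$ an
algebraic group, factors through a morphism $\bar D\to\bB$.
\item We have $A(D)=\cO(\bar D)$.
\end{enumerate}
The group $\bar D$ is functorial in $D$ and compatible with extension
of~$C$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ind}(i) and Proposition~\ref{prop:idem}(i), the group
chunk theorem applies to~$\kappa(\eta)$. This defines $\bar D$, and
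$\bar b$ for generic~$b$. For any $g$, put
$\bar g=\overline{gb}\cdot\bar b^{-1}$, with $b$ generic and independent
of~$g$. If $b'$ is generic and independent of $(g,b)$, then $gb$ and
$b^{-1}b'$ are independent generic points, so $b'$ gives the same value.
Hence $\bar g$ is well defined and multiplicative. The reduction map from
$M(L_\eta\hot L)$ to $\Spec(\tilde L_\eta\otimes\tilde L)$ is surjective,
so generic points of $\bar D$ lift, and therefore all points do.

If $\bar g$ is generic, then $\bar b$ and $\overline{gb}$ are
algebraically independent. Thus $gb$ and $b$ are independent, and
$g=(gb)b^{-1}$ is generic. This proves~(i). A natural homomorphism gives a
$\kappa(\eta)$-point of $\bB$, that is, a rational map from~$\bar D$. It
is generically multiplicative, hence a morphism, which proves~(ii).

Applying (ii) to matrix coefficients gives $A(D)\subset\cO(\bar D)$.
Conversely, the coproduct of $f\in\cO(\bar D)$ lifts to a function on
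$\Spa(L_\eta\hot L_\eta)$. This space covers $D$ by multiplication, and
the residues of the lift are the values of~$f$. So $f\in A(D)$.
\end{proof}

The kernel of reduction is open in $M(D)$ and is usually not closed. The
next lemma compensates for this.

\begin{lem}\label{lem:thick}
Let $D$ be irreducible and let $\bB\subset\bar D$ be a closed subgroup. If
the points of a closed subset $Y\subset D$ reduce into $\bB$, then so do
those of~$\gen Y$. In particular, if $D=\gen Y$, then the reductions of
the points of $Y$ generate~$\bar D$.
\end{lem}

\begin{proof}
We may replace $\bar D$ by a smooth algebraic quotient $\mathbf D$,
embedded in a projective space. Lift its $\tilde L_\eta$-point to an
$\cO_{L_\eta}$-point. Multiplying two copies gives
$\rho:\Spec R^\circ\to\mathbf D$, where $R=L_\eta\hot L_\eta$. On the
cover $\Spa R$ of $D$, the map $\rho$ lifts the reduction. Consider the
projective distances
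\begin{itemize}
\item from $\rho(y)$ to $\rho(y')$, for $y,y'$ over the same point of~$D$;
\item from $\rho(y)\rho(y')$ to $\rho(y'')$, for $y,y',y''$ over
$g,g',gg'$;
\item from $\rho(y)$ to $\bB$, for $y$ over~$Y$.
\end{itemize}
They are continuous functions on compact spaces and are $<1$, so they are
bounded by some $r<1$. Thus $\rho$ induces a homomorphism
$D(L)\to\mathbf D(\cO_L/\fa_r)$. The preimage of $\bB(\cO_L/\fa_r)$ is a
closed subgroup containing~$Y$.
\end{proof}

The proof also shows that the preimage of a Zariski closed subset of
$\mathbf D$ is open in~$M(D)$.

\begin{lem}\label{lem:min}
Let $D$ and $T$ be irreducible subgroups of a compact group, with $T$
normalising $D$ (possibly $T=1$). Let $\bB\subset\bar D$ be a connected
$T$-stable closed subgroup. There is a $T$-stable irreducible subgroup
$E\subset D$ such that $\bar E$ maps onto $\bB$, while no proper connected
$T$-stable closed subgroup of $\bar E$ does.
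\end{lem}

We call $E$ a \emph{minimal lift} of~$\bB$.

\begin{proof}
Choose a type over the generic point of $\bB$, and let $Y$ be the set of
$T$-conjugates of the points of this type. By Lemma~\ref{lem:thick},
$\gen Y$ reduces into~$\bB$. Its types over the generic point of $\bB$
form a closed set. By compactness, $\gen Y$ has a minimal $T$-stable
closed subgroup $E$ meeting this set. The subgroup $E^0$ also meets it, so
$E=E^0$. If a proper subgroup of $\bar E$ as in the statement mapped onto
$\bB$, the same construction inside $E$ would contradict minimality.
\end{proof}

\subsection{Groups with trivial centre}

\begin{lem}\label{lem:central}
Let $Z\subset H$ be irreducible groups. If $\bar Z$ is semi-abelian and
its image in $\bar H$ is central, then $Z$ is central in~$H$.
\end{lem}

\begin{proof}
The group $D=[Z,H]$ is irreducible and normal, and its image in $\bar H$
is trivial by Lemma~\ref{lem:thick}. For independent generic $h\in H$ and
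$d\in D$, the reduction of $hdh^{-1}$ in $\bar D$ is a rational function
of $(\bar h,\bar d)$. So the points of $H$ with trivial reduction act
trivially on~$\bar D$. In particular $\bar D$ is commutative.

Let $c(z,h)\in\bar D$ be the reduction of~$[z,h]$. For $z,h,d$ generic and
independent, $c(z,h)$ is a function of $(\bar z,\bar h)$, so
$c(z,hd)=c(z,h)$. The identity
\[ [z,hh']=[z,h]\cdot h[z,h']h^{-1}, \]
with $h'=d$, shows that $Z$ acts trivially on~$\bar D$. Hence
$c(\cdot,h)$ is a homomorphism for each $h$, and it factors
through~$\bar Z$. Homomorphisms from a semi-abelian variety to a
commutative group are rigid, so $c(\cdot,h)$ is the same homomorphism
$c_0$ for all generic~$h$. The identity now gives $c_0=c_0+h\cdot c_0$.
Thus $c_0=0$, and then $c=0$. By Lemma~\ref{lem:thick}, $\bar D=1$, and so
$D=1$.
\end{proof}

\begin{cor}\label{cor:affine}
Let $H$ be irreducible with trivial centre, and let $E\subset H$ be
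irreducible. Then $\bar E$ is affine, and it is unipotent if its image in
$\bar H$ is unipotent. Moreover $\bar H$ has no non-trivial central torus.
\end{cor}

\begin{proof}
In characteristic $p$, the largest anti-affine subgroup of a connected
group is central and semi-abelian, and the quotient is affine~\cite{Bri}.
Its product with a maximal torus maps onto every semi-abelian quotient.
Hence a minimal lift of a semi-abelian subgroup $\bB\subset\bar E$ has
semi-abelian reduction. If the image of $\bB$ in $\bar H$ is central,
Lemma~\ref{lem:central} gives $\bB=1$. Apply this to the anti-affine part
of $\bar E$, to a maximal torus of $\bar E$, and to a central torus
of~$\bar H$.
\end{proof}

A connected compact group need not be irreducible: for a Tate curve $H$,
the quotient $H/H^0$ is a circle. This cannot happen when $H^0$ has
trivial centre.

\begin{prop}\label{prop:conn}
Let $H$ be a connected compact group. If $H^0$ has trivial centre, then
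$H=H^0$.
\end{prop}

\begin{proof}
Let $N\supset H^0$ be a closed normal subgroup. Then $H/N$ is a Hausdorff
quotient of~$M(H)$. Since $M(H\times H)\to(H/N)^2$ is a quotient map,
$H/N$ is a compact connected topological group. By compactness, there is a
minimal closed subgroup $Y$ with $YH^0=H$.

Suppose that $A(Y)\ne k$. There is a non-trivial homomorphism
$\phi:Y(L)\to\GL_n(\tilde L)$. It lifts to $\GL_n(\cO_L/\fa_r)$ for some
$r<1$, with closed kernel $Y'\ne Y$. So $N=Y'H^0$ is a proper closed
normal subgroup of~$H$. Let $\bB\subset\GL_n$ be the image
of~$\overline{Y^0}$. The coset $\phi(g)\bB$ depends only on the type of
$g$, so it is $k$-rational. It is then locally constant on $M(Y)$ and
takes finitely many values. Thus each $g\in Y$ has a power in
$\ker(\phi)\,Y^0$. Each point of $\ker\phi$ has a $p^m$-th power in~$Y'$.
So $H/N$ is a non-trivial compact connected torsion group, which is
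impossible.

Hence $A(Y)=k$. The group $D=[H^0,Y]$ is irreducible, and $\bar D$ is
affine by Corollary~\ref{cor:affine}. For $f\in A(D)$, the function
$f([h,y])$ lies in $A(H^0)\otimes A(Y)=A(H^0)$, so it equals~$f(1)$. By
Lemma~\ref{lem:thick}, $D=1$. Thus $Y\cap H^0=1$ and $Y^0=1$. Points of
$Y$ with the same type are then equal, so they are all $C$-rational. The
spectral space $|Y|$ has no specialisations, so it is profinite. As
$A(Y)=k$, we get $Y=1$.
\end{proof}

\section{Root subgroups and the rigidity theorem}

In this section $H$ is an irreducible compact group such that $\bar H$ is
semisimple. We assume that $H$ has no non-trivial commutative normal
subgroup over any extension of~$C$.

The group $\bar H$ is the perfection of a semisimple algebraic group. Fix
a maximal torus $\bT$ of the latter, with roots $\Phi$ and root subgroups
$\bU_\alpha$; we use the same symbols for their perfections. Let
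$T\subset H$ be a minimal lift of~$\bT$. Then $\bar T$ is a torus
isogenous to $\bT$, and $T$ is commutative by Lemma~\ref{lem:central}.

\subsection{Weights}

A \emph{cone} is a subset of $X^*(\bT)_{\mathbb Q}\smallsetminus\{0\}$
stable under sums and positive rational multiples. Let $P\subset H$ be an
irreducible subgroup normalised by~$T$. A function $f\in A(P)$ has
\emph{weight} $\chi$ if $f(txt^{-1})=\chi(\bar t)f(x)$. It is an
\emph{eigencharacter} if it is also additive and non-zero.

\begin{df}
Let $\Sigma$ be a cone. A \emph{$\Sigma$-group} is an irreducible subgroup
$P\subset H$, normalised by $T$, such that all weights of the augmentation
ideal of $A(P)$ lie in~$\Sigma$.
\end{df}

We recall some facts on an affine $k$-group $\bP$ with a torus
action~\cite[\S\S2.1, 3.3]{CGP}. For each ray $\rho$, it has a largest
connected stable subgroup $\bP_\rho$ with weights in~$\rho$. The formation
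of $\bP_\rho$ commutes with surjections, and the action is trivial if all
the $\bP_\rho$ are. If the weights of $\bP$ lie in a cone, then $\bP$ is
unipotent and generated by the~$\bP_\rho$. A non-trivial unipotent $\bP$
has an eigencharacter. If the weights of its eigencharacters lie in a cone
$\Sigma$, then so do all its weights, as one sees on the lower $p$-central
series.

In particular, for any $T$-stable irreducible $P\subset H$, a minimal lift
of $\bar P_\rho$ is a $\rho$-group.

For $\mathbf t=(t_1,t_2,t_3)\in T(C)^3$, put
\[ w_{\mathbf t}(x)=t_1xt_1^{-1}\cdot t_2xt_2^{-1}\cdot t_3x^{-1}t_3^{-1},
\qquad \chi(\mathbf t)=\chi(\bar t_1)+\chi(\bar t_2)-\chi(\bar t_3). \]
An eigencharacter $f$ of weight $\chi$ satisfies
$f\circ w_{\mathbf t}=\chi(\mathbf t)f$.

\begin{lem}\label{lem:cone}
Let $P$ be a $\Sigma$-group.
\begin{enumerate}
\item Two $\Sigma$-groups generate a $\Sigma$-group.
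\item If $P'$ is a $\Sigma'$-group and $0\notin\Sigma+\Sigma'$, then
$[P,P']$ is a $(\Sigma+\Sigma')$-group.
\item The subgroup $P^{\mathbf t}=w_{\mathbf t}(P)[P,P]$ is a
$\Sigma$-group.
\item The intersection of a chain of $\Sigma$-groups is a $\Sigma$-group.
\end{enumerate}
\end{lem}

\begin{proof}
The groups in (i)--(iii) are irreducible by Corollary~\ref{cor:comp}; in
(iii) we use that $w_{\mathbf t}$ is a homomorphism modulo~$[P,P]$. Their
reductions are affine. By Lemmas~\ref{lem:fun}(ii) and~\ref{lem:thick},
each reduction is generated by the images of equivariant pointed morphisms
from $\bar P$, $\bar P'$ or their products. A long enough product of these
morphisms and their inverses is dominant, and this bounds the weights.
In~(ii) the morphism is trivial on both axes, so only weights in
$\Sigma+\Sigma'$ occur.

For (iv), let $D=\bigcap P_i$, and let $e\in M(D)$ be a cluster point of
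the generic types of the~$P_i$. By separate continuity, $x*e=e$ for all
$x\in M(D)$. Hence $D=D^0$, and $\bar D$ is unipotent by
Corollary~\ref{cor:affine}. Let $f$ be an eigencharacter of $D$ of
weight~$\chi$. By Lemma~\ref{lem:fun}(i), it extends to an approximate
function on some $P_i$, which is additive and of weight $\chi$ modulo
some $\fa_r$ with $r<1$. Dividing by a constant of absolute value
$\max_{P_i}|f|\ge1$ gives an eigencharacter of~$P_i$. So
$\chi\in\Sigma$.
\end{proof}

\begin{lem}\label{lem:disjoint}
Let $P$ be a $\Sigma$-group and $P'$ a $\Sigma'$-group, with
$\Sigma\cap\Sigma'=\emptyset$. Then $T$ fixes no non-trivial point of $P$,
and $P\cap TP'=1$.
\end{lem}

\begin{proof}
Let $\chi'\ne0$ and $\chi\notin\mathbb Q_{>0}\chi'$ be characters
of~$\bar T$. We claim that some triple $\mathbf t$ satisfies
$\chi'(\mathbf t)=0\ne\chi(\mathbf t)$. This is clear if $\chi=0$.
Otherwise it is enough to find a triple in $\bar T$ over an algebraically
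closed valued field containing~$k$. Take $t_1$ with
$|\chi'(t_1)|<1<|\chi(t_1)|$, take $t_2=1$, and take $t_3$ with unit
coordinates and $\chi'(t_3)=1+\chi'(t_1)$. Enlarging $C$, we may assume
that such triples exist in $T(C)$ for all pairs $(\chi,\chi')$.

Let $d\in P(C)$ be fixed by~$T$. By Lemma~\ref{lem:cone}(iv) there is a
minimal $\Sigma$-group $Q$ containing~$d$. If $Q\ne1$, it has an
eigencharacter of some weight~$\chi'$. For $\chi'(\mathbf t)=0$ the group
$Q^{\mathbf t}$ is smaller than $Q$, yet it contains
$w_{\mathbf t}(d)=d$. So $d=1$.

Suppose that $D=(P\cap P')^0$ is non-trivial. Its reduction is unipotent,
so it has an eigencharacter~$f$. By symmetry we may assume that the weight
$\chi$ of $f$ is not in~$\Sigma$. The set where $f\ne0$ is closed, so
there is a minimal $\Sigma$-group $Q$ such that $f$ does not vanish on
$D\cap Q$. Let $\chi'$ be the weight of an eigencharacter of $Q$, and
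choose $\mathbf t$ as above. Then $Q^{\mathbf t}\ne Q$, but $f$ does not
vanish on $w_{\mathbf t}(D\cap Q)\subset D\cap Q^{\mathbf t}$. This is a
contradiction, so $D=1$.

By Corollary~\ref{cor:comp}(iii), $T$ now fixes $P\cap P'$, which is
therefore trivial. Finally, if $d\in P\cap TP'$, then
$[t,d]\in P\cap P'$ for all $t\in T$, so $d=1$.
\end{proof}

\subsection{The big cell}

For $\alpha\in\Phi$, let $U_\alpha$ be a $T$-stable minimal lift
of~$\bU_\alpha$. It is a $\mathbb Q_{>0}\alpha$-group. Choose linear forms
$\ell_1,\ell_2$ in general position. Call $\alpha$ positive if
$\ell_1(\alpha)>0$, and order the roots of each sign by $\ell_2/\ell_1$.
No root then lies in the cone spanned by the later roots of the same sign.
The roots in the open cone spanned by two of them lie strictly between the
two.

\begin{prop}\label{prop:cell}
\begin{enumerate}
\item The multiplication map
$\prod_{\alpha<0}U_\alpha\times T\times\prod_{\alpha>0}U_\alpha\to H$ is
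injective. We have $\bar T=\bT$ and $\bar U_\alpha=\bU_\alpha$.
\item Every $\Sigma$-group lies in
$\gen{U_\alpha:\alpha\in\Sigma\cap\Phi}$.
\item The products $U^\pm=\prod_{\pm\alpha>0}U_\alpha$ are subgroups. Each
factor normalises the product of the later ones, which is a subgroup.
\item The set $U^-TU^+$ consists of all points reducing into the big cell
of~$\bar H$.
\end{enumerate}
\end{prop}

\begin{proof}
Injectivity follows from Lemmas~\ref{lem:cone}(i) and~\ref{lem:disjoint}.
The map is thus an isomorphism onto its image. By
Proposition~\ref{prop:red}(i), it sends the generic type of the product to
that of~$H$. These two types therefore have the same field~$\kappa$. So
the induced morphism from the product of the reductions to $\bar H$ is
birational, which proves~(i).

Let $P$ be a $\rho$-group, for a ray~$\rho$. If $\rho$ contains a root
$\alpha$, repeat the argument with $\gen{P,U_\alpha}$ in place
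of~$U_\alpha$. This group has reduction $\bU_\alpha$, so it
equals~$U_\alpha$. If $\rho$ contains no root, insert $P$ as a further
factor; birationality gives $P=1$. A $\Sigma$-group $P$ is generated by
minimal lifts of the $\bar P_\rho$, so (ii) follows.

By (ii) and Lemma~\ref{lem:cone}(ii), for $\beta\ne\pm\alpha$ we have
\begin{equation}\label{eq:comm}
[U_\alpha,U_\beta]\subset
\gen{U_\gamma:\gamma\in\mathbb Q_{>0}\alpha+\mathbb Q_{>0}\beta}.
\end{equation}
This gives (iii) by induction. The closed set $U^-TU^+$ contains all
generic points. If $\bar g$ lies in the big cell, then $agb$ is generic
for independent generic $a\in U^-$ and $b\in TU^+$. This proves~(iv).
\end{proof}

\subsection{From root subgroups to untilts}

Fix a root $\alpha$ and write $U=U_\alpha$. Choose $u\in U(C)$ with
$\bar u\ne0$. For generic $t\in T$ the point $tut^{-1}$ is generic in~$U$.
So every generic point is a $T$-conjugate of $u$, and every point is a
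quotient of two such conjugates. Thus $U/[U,U]$ is a cyclic
$\mathbb Z[T]$-module, that is, a commutative ring with identity~$u$. An
element with non-zero reduction is a unit: multiplication by it is
surjective, by Proposition~\ref{prop:red}(i).

\begin{lem}\label{lem:abelian}
The group $U$ is commutative.
\end{lem}

\begin{proof}
Suppose that $D=[U,U]$ is non-trivial. Since $\bar U$ and $\bar D$ are
unipotent, $D$ has a $U$-invariant eigencharacter~$f$. The function
$f([x,y])\in\cO(\bar U\times\bar U)$ is non-zero, bi-additive and
alternating. It is therefore a combination of monomials $x^{p^i}y^{p^j}$
with $i\ne j$. So the weight of $f$ is $p^am\alpha$, where $m>1$ is prime
to~$p$. Choose $s\in T(C)$ such that $\alpha(\bar s)$ has order~$m$. Then
$s$ preserves $f$, and $1-s$ is a unit of~$U/D$.

Every $x\in U$ can thus be written $x=y\cdot sy^{-1}s^{-1}\cdot d$, with
$d\in D$ and $y$ unique modulo~$D$. The value $\phi(x)=f(d)$ does not
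depend on $y$, because $f$ is invariant under $U$ and~$s$. The rule $\phi$
is natural, so for generic $x$ it depends only on~$\bar x$. On the other
hand $\phi(xd')=\phi(x)+f(d')$ for $d'\in D$, and $D$ has trivial image
in~$\bar U$. Hence $f=0$, a contradiction.
\end{proof}

Write $R_\alpha$ for the compact ring $U$, in additive notation.

\begin{prop}\label{prop:ring}
After enlarging $C$, there are an untilt $\sharp_\alpha$, a real number
$r_\alpha\in[0,1)$ and an isomorphism of ring diamonds
\[ R_\alpha(L)\simeq\cO_{L^{\sharp_\alpha}}/\{|y|\le r_\alpha\}. \]
\end{prop}

\begin{proof}
Put $R=R_\alpha$. By Lemma~\ref{lem:fun}, reduction lifts to a ring
homomorphism $f:R\to\cO_L/\fa_r$ for some $r<1$. It is surjective, by
Proposition~\ref{prop:red}(i) for the unit disc. Let $N_1$ be its kernel
and $N_{n+1}=\gen{N_1\cdot N_n}$. These are closed ideals, and
$p\in N_1$.

We first show that $N=\bigcap N_n$ is zero. The torus acts trivially on
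$N/N^0$ and some $1-s$ is a unit, so $N$ is irreducible. If $N\ne0$, it
has an eigencharacter~$g$. The formula $g(ax)=\chi(a)g(x)$ defines a
natural ring homomorphism $\chi:R\to\tilde L$. It factors through
$\bar U=\mathbb G_a$, so it is a power of Frobenius. Replacing $g$ by a
$p$-power of itself, we may assume that $\chi(a)=\bar a$.

By Lemma~\ref{lem:fun}(i), there are $r_1\in(r,1)$ and $n$ such that $g$
extends approximately to $N_n$, with $r|g|\le r_1$ and
\[ g(x+y)\equiv g(x)+g(y),\qquad g(ax)\equiv f(a)g(x)\pmod{\fa_{r_1}} \]
for $x,y\in N_n$ and $a\in R$. Then $\{|g|\le r_1\}$ is a closed subgroup
of $N_n$ containing $N_1\cdot N_n$. It contains $N$, which is absurd. So
$N=0$, and by compactness $R=\varprojlim R/N_n$.

We can now apply Fontaine's construction. For $x\in\cO_L$, let $\tau(x)$
be the point congruent to $y^{p^n}$ modulo $N_n$ whenever
$f(y)\equiv x^{1/p^n}$. The map $\tau$ has closed graph, and
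\[ \theta:W(\cO_L)\to R,\qquad \sum p^i[x_i]\mapsto\sum p^i\tau(x_i) \]
is a ring homomorphism. Since $\tau(x)$ reduces to $\bar x$, the image of
$\tau$ contains all generic points. So $\theta$ is surjective.

Let $a\in R$ be generic. Then $a+p$ is generic with the same reduction, so
$a=\tau(x)$ and $a+p=\tau(y)$ with $\bar x=\bar y$. The element
\[ \xi=p+[x]-[y] \]
lies in the kernel of $\theta$, and its image in $W(\tilde L)$ is~$p$.
Enlarge $C$ to contain $x$ and~$y$. Then $\xi$ is primitive of degree one,
and $W(\cO_L)/\xi=\cO_{L^\sharp}$ for an untilt $\sharp$ of $C$, which has
characteristic $p$ if $x=y$~\cite{FF,SW}. The induced surjection
$\cO_{L^\sharp}\to R$ sends $z^\sharp$ to $\tau(z)$, so it is a morphism.
Its kernel is a closed proper ideal, hence a disc of radius
$r_\alpha<1$.
\end{proof}

We write $u_\alpha:R_\alpha\to U_\alpha$ for the identity map, and
$\tau_\alpha$ for the map~$\tau$. Let $\bT(\cO)$ be the compact group with
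points~$\bT(\cO_L)$. It is uniquely $p$-divisible.

\begin{lem}\label{lem:lambda}
There is a surjective homomorphism $\lambda:\bT(\cO)\to T$, compatible
with reduction, such that
$\lambda(z)u_\alpha(y)\lambda(z)^{-1}=u_\alpha(\tau_\alpha(\alpha(z))\,y)$
for every root~$\alpha$.
\end{lem}

\begin{proof}
Lift reduction to a homomorphism $\rho:T\to\bT(\cO_L/\fa_r)$. For $r$
close to $1$, each $t\in T$ acts on the quotient $\cO_L/\fa_r$ of
$R_\alpha$ by $\alpha(\rho(t))$. Both $\rho$ and the $p$-th power map of
$T$ are surjective, by Proposition~\ref{prop:red}(i). Hence the closed
subgroups
\[ \Lambda_n=\{(z,t^{p^n}):\rho(t)\equiv z^{1/p^n}\}\subset
\bT(\cO)\times T \]
map onto both factors. They decrease with $n$, so their intersection
$\Lambda$ also maps onto both factors. If $(z,t)\in\Lambda$, then $t$ acts
on $R_\alpha$ by $\tau_\alpha(\alpha(z))$. If moreover $z=1$, then $t$
centralises the big cell, so $t=1$. Thus $\Lambda$ is a graph.
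\end{proof}

\subsection{Relations in rank one}

\begin{lem}\label{lem:weyl}
Each reflection $s=s_\alpha$ is represented by the reduction of a point
$n\in H$ such that $n\lambda(z)n^{-1}=\lambda(sz)$ and
$nU_\beta n^{-1}=U_{s\beta}$ for all~$\beta$.
\end{lem}

\begin{proof}
Call $t\in T$ regular if $\beta(\bar t)\ne1$ for all roots~$\beta$. Then
$t-1$ is invertible on each~$U_\beta$. By Proposition~\ref{prop:cell}, the
centraliser of $t$ meets $U^-TU^+$ in $T$, and every point of $tU^\pm$ is
$U^\pm$-conjugate to~$t$.

Let $n_0$ lift a representative of $s$, and put $T'=n_0Tn_0^{-1}$. This is
another minimal lift of $\bT$; let $U'^-$ be its negative subgroup. Choose
a regular $t'\in T'$. As in Proposition~\ref{prop:cell}(iv), we have
$t'=vb$ with $v\in U'^-$ and $b\in TU^+$, and then $\bar v=1$. The point
$b=v^{-1}t'$ is $U'^-$-conjugate to $t'$ and $U^+$-conjugate to some
$t\in T$. Both conjugating elements have trivial reduction, since their
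reductions centralise~$\bar t'$. So $t=gt'g^{-1}$ with $\bar g=1$. The
group $gT'g^{-1}$ centralises $t$ and reduces onto $\bT$, so it
equals~$T$.

Put $n=gn_0$. The homomorphism $z\mapsto n\lambda(z)n^{-1}\lambda(sz)^{-1}$
has irreducible image. The reduction of this image is a torus mapping
trivially to $\bar H$, so the image is trivial by
Corollary~\ref{cor:affine}. The last claim follows from
Proposition~\ref{prop:cell}(ii).
\end{proof}

We use $n$ to identify $R_{-\alpha}$ with~$R_\alpha$.

\begin{prop}\label{prop:sl2}
After rescaling $u_\alpha$ by a unit, we have
\begin{equation}\label{eq:sl2}
u_\alpha(v)\,u_{-\alpha}(y)=u_{-\alpha}\Big(\frac y{1+vy}\Big)\,
\lambda(\alpha^\vee(x))\,u_\alpha\Big(\frac v{1+vy}\Big)
\end{equation}
for all $v\in R_\alpha^\times$, $y\in R_\alpha$ and $x\in\cO_L^\times$ with
$\tau_\alpha(x)=1+vy$.
\end{prop}

\begin{proof}
The point $nu_{-\alpha}(1)$ reduces into the big cell and commutes with
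the image under $\lambda$ of the torus $(\ker\alpha)^\circ$. So it lies in
$U_{-\alpha}TU_\alpha$. After multiplying $n$ by a point of $T$ and
rescaling $u_\alpha$, we have $nu_{-\alpha}(1)=u_{-\alpha}(a)u_\alpha(1)$
with $a$ a unit. Choose $z$ with $\alpha(z)=x^{-1}$. Multiplying by
$\lambda(sz)$ on the left and by $\lambda(z)^{-1}$ on the right gives
\[ nu_{-\alpha}(\tau_\alpha x)=u_{-\alpha}(a/\tau_\alpha x)\,
\lambda(\alpha^\vee(x))\,u_\alpha(1/\tau_\alpha x). \]
Eliminate $n$ and conjugate by~$T$. We obtain \eqref{eq:sl2}, except that
the first argument on the right is $m_v(y)=cy/(1+vy)$, with $c=-a$. The
additivity of $u_\alpha$ gives $m_v(m_{v'}(y))=m_{v+v'}(y)$ for generic
$v,v',y$. This reads $(c-1)(1+v'y)=0$, so $c=1$.
\end{proof}

Put $K_\alpha=\{x\in\cO_L^\times:\tau_\alpha(x)=1\}$. Taking $y=0$
in~\eqref{eq:sl2} shows that $\lambda\circ\alpha^\vee$ kills~$K_\alpha$.
Considering the action on $U_\beta$, we find
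\begin{equation}\label{eq:ker}
x^{\langle\beta,\alpha^\vee\rangle}\in K_\beta
\quad\text{for all }x\in K_\alpha.
\end{equation}
If $r_\alpha>0$, then $K_\alpha$ contains a disc of positive radius. If
$r_\alpha=0$, then $K_\alpha$ is the group $\mathbb Z_p(1)$ of the untilt
$\sharp_\alpha$; it consists of $C$-points, and is trivial in
characteristic~$p$.

\begin{lem}\label{lem:untrunc}
We have $r_\alpha=0$ for every root~$\alpha$.
\end{lem}

\begin{proof}
Suppose that $r_\alpha>0$. By~\eqref{eq:ker}, $r_\beta>0$ for all $\beta$
in the irreducible component $\Psi$ of~$\alpha$. We claim that
$E=u_\alpha(\{|x|\le\sqrt{r_\alpha}\})$ commutes with a neighbourhood of
$1$ in~$H$. It is enough to check this on each factor of the big cell. It
is clear for $U_\alpha$, and for $U_\beta$ with $\beta\notin\Psi$
by~\eqref{eq:comm}. A point of $T$ commutes with $E$ if it acts on
$R_\alpha$ by $1+e$ with $|e|\le\sqrt{r_\alpha}$.

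Let $\beta\in\Psi$ with $\beta\ne\alpha$, and choose $r\in(r_\beta,1)$. On
the perfectoid polydisc $|x|\le1$, $|y|\le r$, the commutator
$[u_\alpha(\tau_\alpha x),u_\beta(\tau_\beta y)]$ has trivial reduction,
so it lies in the big cell. It is trivial exactly where finitely many
morphisms to the rings $R_\gamma$ vanish: its root coordinates, and the
elements $t-1$ given by its component $t\in T$.

For $\varepsilon>r_\gamma$, such a morphism is represented within
$\varepsilon$ by a power series $F$ on the $\sharp_\gamma$-untilt of the
polydisc. We have $|F|<\varepsilon$ on the polydiscs of radii
$(r_\alpha,r)$ and $(1,r_\beta)$. By logarithmic convexity, the same holds
for the radii $(\sqrt{r_\alpha},\sqrt{rr_\beta})$. The commutator is
therefore trivial there. As $\sqrt{rr_\beta}>r_\beta$, the claim follows.

The groups $E_\delta=u_\alpha(\{|x|\le r_\alpha+\delta\})$ are non-trivial
and shrink to~$1$ as $\delta\to0$. By compactness, for small $\delta$ all
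$H$-conjugates of $E_\delta$ lie in the neighbourhood just found. They
then commute with one another and generate a commutative normal subgroup,
contrary to our assumption.
\end{proof}

\subsection{Rigidity}

For a split group $\bG$ and an untilt $\sharp$, let $\bG(\cO^\sharp)$ be
the compact group with points $\bG(\cO_{L^\sharp})$. It is irreducible.
Its generic type is the Gauss point, and its reduction is the perfection
of~$\bG_k$.

\begin{thm}\label{thm:rigid}
Let $H$ be an irreducible compact group with semisimple reduction, having
no non-trivial commutative normal subgroup over any extension of~$C$.
After enlarging $C$, there are split simple adjoint groups $\bG_i$ and
untilts $\sharp_i$ such that $H\simeq\prod_i\bG_i(\cO^{\sharp_i})$.
\end{thm}

\begin{proof}
Let $\alpha,\beta$ be adjacent simple roots. By~\eqref{eq:ker}, either
both untilts have characteristic $p$, or $K_\alpha$ and $K_\beta$ span the
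same $\mathbb Q_p$-line in $1+\fm_C$. In the second case the untilts
differ by a power of Frobenius~\cite[Ch.~2]{FF}.

Replacing $(\beta,\beta^\vee)$ by $(p^j\beta,p^{-j}\beta^\vee)$ twists
$\sharp_\beta$ by Frobenius and preserves Lemma~\ref{lem:lambda}
and~\eqref{eq:sl2}. We may therefore arrange that all simple roots in the
$i$-th component of the Dynkin diagram have the same untilt~$\sharp_i$; no
change is needed in characteristic~$p$. The new Cartan numbers lie in
$\mathbb Z[1/p]$. In characteristic zero they preserve $\mathbb Z_p(1)$
by~\eqref{eq:ker}, so they are integers. The new matrix is diagonally
conjugate to the old one, hence is a Cartan matrix of finite type.

Let $\bG_i$ be the pinned adjoint groups given by its blocks, and put
$H'=\prod\bG_i(\cO^{\sharp_i})$. It has root maps $u'_{\pm\alpha}$ for
$\alpha$ simple. Let $\lambda'(z)$ be the point of its torus on which each
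simple root $\alpha$ takes the value~$\alpha(z)^\sharp$. Then
Lemma~\ref{lem:lambda} and~\eqref{eq:sl2} hold in~$H'$. We follow the
graph argument of Takeuchi and Steinberg~\cite{Ste}. Let
$\Gamma\subset H\times H'$ be the closed subgroup generated by
\[ \Theta=\{(\lambda(z),\lambda'(z))\}\quad\text{and}\quad
V_{\pm\alpha}=\{(u_{\pm\alpha}(y),u'_{\pm\alpha}(y))\},\quad
\alpha\text{ simple}. \]
It is irreducible, and it maps onto both factors by
Proposition~\ref{prop:red}(i).

By Lemma~\ref{lem:thick}, a long enough product of independent generic
points of these subgroups is generic in~$\Gamma$. For distinct simple
roots, $V_\alpha$ commutes with $V_{-\beta}$ by~\eqref{eq:comm}. Using
this and~\eqref{eq:sl2}, we move all negative letters of the product to
the left and all positive letters to the right. Each use of~\eqref{eq:sl2}
is legitimate. Indeed, parameters are only multiplied by units, and the
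residue of $1+vy$ is a function of the initial residues that equals $1$
when the root parameters vanish.

For $\alpha$ simple, place $\alpha$ first in the order of positive roots.
The $\alpha$-coordinate $x_\alpha$ on the big cell then satisfies
$x_\alpha(gv)=x_\alpha(g)+x_\alpha(v)$ for $v\in U^+$. The rearrangement
above is the same in both factors, so
\[ x_\alpha(g)=x'_\alpha(g')\quad\text{for all generic }(g,g')\in\Gamma. \]

Consider the closed normal subgroup $N=\{g:(g,1)\in\Gamma\}$ of~$H$.
Translating a generic point by $(u_\alpha(y),1)$ shows that
$N\cap U_\alpha=1$ for $\alpha$ simple. By Lemma~\ref{lem:weyl} this holds
for all roots. So $N^0$ contains no non-trivial $\rho$-group, and $T$ acts
trivially on its reduction. By Lemma~\ref{lem:central}, applied to
$T\subset TN^0$, the torus $T$ centralises~$N^0$. So do its conjugates,
which generate~$H$. Thus $N^0=1$. By Corollary~\ref{cor:comp}(iii), $N$ is
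central, so $N=1$.

The same argument applies to $H'$, which satisfies the hypotheses of this
section. Hence $\Gamma$ is the graph of an isomorphism.
\end{proof}

\section{The classification}

\subsection{Maximal quasi-compact open subgroups}

Call a locally spatial diamond \emph{smooth} if it is
$\ell$-cohomologically smooth over $C$ for some prime $\ell\ne p$. We use
three consequences~\cite[\S23]{Sch}. It is locally of finite
$\mathrm{dim.trg}$, it is universally open over $C$, and its quasi-compact
open subsets have finitely many connected components. If it is also
partially proper, then the closure $\widehat W$ of a quasi-compact open
subset $W$ is the canonical compactification of~$W$. This is a compact
diamond with the same rank one points as~$W$.

\begin{df}
A group diamond $G$ is \emph{semisimple} if, for every extension $L$, no
non-trivial commutative subgroup sheaf of $G_L$ is normalised by an open
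subgroup. A quasi-compact open subgroup of $G$ is \emph{maximal} if, over
every extension, it is contained in no other such subgroup.
\end{df}

In this subsection we also use points with values in $(L,L^+)$, where
$L^+\supset\cO_C$ is a valuation subring of~$\cO_L$. An element of
$\tilde L$ is \emph{integral} if it lies in $L^+/\fm_L$.

\begin{lem}\label{lem:open}
Let $W$ be a quasi-compact open subset of a smooth partially proper
diamond. Every $f\in A(\widehat W)$ takes integral values on $W(L,L^+)$.
\end{lem}

\begin{proof}
The conditions $|f(x)|\ge1$ and $|z|\le|f(x)|$ define an open subset of
$W\times\mathbb A^1$. Its image in the adic line is open. If some value of
$f$ is not integral, this image meets $\{|z|>1\}$. Classical points are
dense for the constructible topology, so the image contains some $c\in C$
with $|c|>1$. Then $|f|\ge|c|$ at a rank one point of $W$, which is false.
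\end{proof}

\begin{prop}\label{prop:max}
Let $G$ be smooth, partially proper and semisimple. Let $J$ be a maximal
quasi-compact open subgroup, and put $H=\widehat J$. Then $H^0$ is open
and of finite index in $H$, and it satisfies the hypotheses of
Theorem~\ref{thm:rigid}.
\end{prop}

\begin{proof}
The centre of $H^0$ is normalised by $J$, so it is trivial. By
Proposition~\ref{prop:conn}, $H^0$ is the identity component of~$H$. Thus
$H^0\cap J$ is open in $G$, and $H^0$ has no non-trivial commutative
normal subgroup. By Corollary~\ref{cor:affine}, it remains to show that
the unipotent radical $\mathbf N$ of $\overline{H^0}$ is trivial. We may
assume that each component of $H$ has a $C$-point.

The group scheme $\Spec A(H)$ has identity component~$\overline{H^0}$.
Choose a representation $\phi$ of it with profinite kernel. Put $\phi$ in
block upper triangular form $(\phi_{ij})$, with irreducible diagonal
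blocks. These blocks are trivial on~$\mathbf N$.

We claim that $g\in H(L,L^+)$ lies in $J$ if, and only if,
$\phi(g)\in\GL_n(L^+/\fm_L)$. One direction is Lemma~\ref{lem:open}. For
the other we may assume that $g\in H^0$. Since $\phi$ is an integral
morphism, $\bar g$ is an integral point of~$\overline{H^0}$. Let
$b\in H^0(F)$ be generic and independent of~$L$. Give $\tilde L(\bar b)$
the Gauss valuation attached to $L^+/\fm_L$, and extend it to get a ring
$F^+$ above~$L^+$. This valuation is trivial on~$\kappa(b)$. It is
invariant under translation by $\bar g$, so it is also trivial
on~$\kappa(gb)$. Hence $b$ and $gb$, as $(F,F^+)$-points, factor through
rank one points of~$H$. Both lie in $J$, and so does~$g$.

By Lemma~\ref{lem:fun}(i), extend $\phi$ to a block upper triangular
matrix of approximate functions near~$H$. Let $W$ be a small quasi-compact
open neighbourhood of~$H$. There is $r<1$ such that
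$\phi(xy^{-1})\phi(y)\equiv\phi(x)$ modulo $\fa_r$ for all $x,y\in W$. For
$s\ge1$, the conditions
\[ |m_{ij}|\le s^{j-i},\qquad |\det m_{ii}|=1 \]
define a group of block upper triangular matrices. Its preimage
$J_s\subset W$ is quasi-compact and open.

By the claim, $J_1\cap H=J$. By compactness of the constructible topology,
we may shrink $W$ so that $J_1=J$. Then $\bigcap_{s>1}J_s\subset H$, and
so $J_sJ_s^{-1}\subset W$ for $s>1$ close to~$1$. The congruence above now
shows that $J_s$ is a subgroup. By maximality, $J_s=J$.

If $\mathbf N\ne1$, choose $g\in H^0(L)$ reducing to its generic point.
Choose $L^+$ so that $\phi(g)$ is not integral. This $(L,L^+)$-point lies
in $J_s$ but not in $J$, a contradiction.
\end{proof}

\subsection{Local isomorphisms}

A \emph{standard group} is a finite product $\cG=\prod\bG_i^\diamond$,
where $\bG_i$ is simple and adjoint over an untilt~$C^{\sharp_i}$. Thus
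$\cG(L)=\prod\bG_i(L^{\sharp_i})$. Twisting an untilt by Frobenius does
not change this group, so we fix one untilt in each Frobenius class. We
pin the $\bG_i$ and put $\cG^\circ=\prod\bG_i(\cO^{\sharp_i})$. Its
principal congruence subgroups are polydiscs.

Call an isomorphism of standard groups \emph{algebraic} if it is a product
over the untilts of isomorphisms of algebraic groups, or of their
perfections in characteristic~$p$. An algebraic automorphism of $\cG$ is
uniquely of the form $\Int(h)\circ\delta$, where $h\in\cG(C)$ and $\delta$
preserves the pinning. The automorphism $\delta$ is determined by its
effect on the character group of the torus, with $p$ inverted
(compare~\cite{CW}). So these $\delta$ form a countable group $\Delta$,
independent of~$C$.

The next result is an analogue of a theorem of Pink over local
fields~\cite{Pin}.

\begin{prop}\label{prop:local}
Let $\cG,\cG'$ be standard, and let $K\subset\cG^\circ$ be a principal
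congruence subgroup. Let $\sigma:K\to\cG'$ be an injective homomorphism
whose image is a neighbourhood of~$1$. Then $\sigma$ extends uniquely to
an algebraic isomorphism $\cG\to\cG'$.
\end{prop}

\begin{proof}
Two morphisms from $K$ to $\cG'$ that agree on the $C$-points near $1$ are
equal, because their coordinates are power series on a perfectoid
polydisc. So we may argue with $C$-points near $1$, where $\sigma$ is a
homeomorphism. Choose $x$ such that $x$ and $\sigma(x)$ are both strongly
regular. After conjugation, $\sigma$ identifies the germs of the standard
tori $T$ and $T'$, which are their centralisers.

Let $\alpha$ be a root. The centraliser of the germ of $\ker\alpha$ is
larger than the germ of~$T$. So $\sigma$ maps the germ of $\ker\alpha$
into $\ker\alpha'$ for some root~$\alpha'$. Arguing with $\sigma^{-1}$, we
see that it identifies these two germs. It therefore identifies the germs
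of their centralisers, which are Levi subgroups of semisimple rank one.

The image of $(K\cap T)(K\cap U_\alpha)$ is solvable and contains the germ
of~$T'$. Near $1$ it thus lies in one of the two Borel subgroups of that
Levi subgroup containing $T'$, say in~$T'U_{\alpha'}$. Taking commutators
with $T$, we get
\[ \sigma(u_\alpha(y))=u_{\alpha'}(\psi(y)),\qquad
\psi(\alpha(t)y)=\alpha'(\sigma t)\,\psi(y) \]
for small $y$ and $t$ near~$1$. Here $\psi$ is an injective additive
morphism between discs over untilts $\sharp$ and~$\sharp'$.

Expand $\psi(x^\sharp)=\sum c_a(x^a)^{\sharp'}$, with $a>0$
in~$\mathbb Z[1/p]$. The second relation shows that only one exponent
occurs, and injectivity shows that it is a power~$p^n$. So
$x^\sharp\mapsto(x^{p^n})^{\sharp'}$ is an isomorphism of fields. Hence
$\sharp'=\sharp$, and $n=0$ in characteristic zero. We also get
$\alpha'(\sigma t)=\alpha(t)^{p^n}$.

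Thus $\sigma$ respects the decomposition according to untilts. In the
coordinates of the big cell it is a rational map, after perfection in
characteristic~$p$. It is multiplicative on a Zariski dense set, so it
extends to a homomorphism. The same holds for~$\sigma^{-1}$.
\end{proof}

\begin{cor}\label{cor:family}
Let $W$ be a connected proper diamond. Let $\sigma:W\times K\to\cG$ be a
morphism such that each $\sigma_w$ satisfies the hypotheses of
Proposition~\ref{prop:local}. Then $\sigma_w=\Int(h(w))\circ\delta$ for a
morphism $h:W\to\cG$ and a constant $\delta\in\Delta$.
\end{cor}

\begin{proof}
For $\delta\in\Delta$, let $Z_\delta\subset W\times\cG$ be the set of
$(w,h)$ with $\sigma_w=\Int(h)\circ\delta$. It is closed, since the
equality can be tested on~$K(C)$. It is also bounded. Indeed
$h\delta(K)h^{-1}$ stays in a fixed bounded set, and this bounds all roots
on the toral part of the Cartan decomposition of~$h$.

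The images of the $Z_\delta$ thus partition $M(W)$ into countably many
closed sets. By Sierpiński's theorem on connected compact spaces, only one
of them is non-empty. For this $\delta$, the set $Z_\delta$ is the graph
of a morphism.
\end{proof}

Neither of these two statements requires $C$ to be large.

\subsection{Semisimple group diamonds}\label{ss:main}

We now let $C$ be any algebraically closed perfectoid field of
characteristic~$p$.

\begin{thm}\label{thm:main}
Let $G$ be a connected, smooth, partially proper group diamond over~$C$.
The following conditions are equivalent:
\begin{enumerate}
\item $G$ is semisimple and has a maximal quasi-compact open subgroup;
\item $G\simeq\prod_{i=1}^n\bG_i^\diamond$, where each $\bG_i$ is a simple
adjoint algebraic group over an untilt of~$C$.
\end{enumerate}
The untilts in (ii) are unique up to order and Frobenius.
\end{thm}

\begin{proof}
We begin with a remark on a standard group~$\cG$. Let $g\in\cG(C)$ have
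non-integral $i$-th component. Then every bounded subset of
$\bG_i^\diamond$ lies in a finite product of sets
$\cG^\circ g^{\pm1}\cG^\circ$. Indeed, by the Cartan decomposition we may
take $g$ in the torus. Every root of $\bG_i$ has a Weyl conjugate $\beta$
with $|\beta(g)|>1$. So such products contain any bounded subset of a root
subgroup, and hence any bounded subset of~$\bG_i^\diamond$.

(ii) $\Rightarrow$ (i). A commutative subgroup normalised by an open
subgroup projects, in each factor, to a subgroup with commutative normal
Zariski closure. It is therefore trivial. A quasi-compact open subgroup
containing $\prod\bG_i(\cO^{\sharp_i+})$ has only integral rank one
points, by the remark. By Lemma~\ref{lem:open}, it equals
$\prod\bG_i(\cO^{\sharp_i+})$.

(i) $\Rightarrow$ (ii). We first allow $C$ to be enlarged. By
Proposition~\ref{prop:max} and Theorem~\ref{thm:rigid}, a compact
neighbourhood $H^0$ of $1$ in $G$ is identified with $\cG^\circ$, for a
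standard group~$\cG$.

Let $W\subset G$ be connected, quasi-compact and open. By compactness,
$\widehat W$ conjugates some congruence subgroup $K$ into~$H^0$.
Corollary~\ref{cor:family} applies to this family. The resulting element
of $\Delta$ is locally constant on $G$, hence trivial. We obtain a
homomorphism $h:G\to\cG$ such that $g$ and $h(g)$ act in the same way
near~$1$. It is the identity on~$H^0$. A point of its kernel centralises
an open subgroup, so $h$ is injective by semisimplicity.

Suppose that the $i$-th component of $h$ were integral at all rank one
points. Apply Lemma~\ref{lem:open} to the reductions of its coordinates,
on a quasi-compact open neighbourhood of~$H^0$. They would be integral on
$H^0(L,L^+)$ for every $L^+$, which is false. So the remark applies to
each factor. Every bounded subset of $\cG$ then lies in the image of a
compact subset of $G$, and $h$ is an isomorphism.

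It remains to descend an isomorphism $\iota:G_{C'}\simeq\cG$ from an
extension $C'$ to~$C$. By Proposition~\ref{prop:local}, the Frobenius
classes of the untilts are invariants of the group; this also proves
uniqueness. Each class of characteristic zero is a line
$\epsilon^{\mathbb Q_p}$ in $1+\fm_{C'}$, and this line has finitely many
images under the $C$-embeddings of $C'$ in any extension. So $\epsilon$
has at most $2^{\aleph_0}$ conjugates. An element outside $C$ has
arbitrarily many, so $\epsilon\in C$. Thus $\cG$ is defined over~$C$.

The space $\Spa(C'\hot_CC')$ is connected~\cite[\S14]{Sch}. Over it, the
two pullbacks of $\iota$ differ by a family of automorphisms of $\cG$,
trivial on the diagonal. An automorphism of $\cG$ is determined by its
germ at $1$, since $\cG$ acts faithfully on its own germ. By
Corollary~\ref{cor:family}, the family is therefore a cocycle with values
in~$\cG$. Torsors under linear algebraic groups on perfectoid spaces
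satisfy v-descent~\cite[\S\S17.1, 19.5]{SW}, and the fields
$C^{\sharp_i}$ are algebraically closed. So the cocycle is trivial, and
$G\simeq\cG$.
\end{proof}

\begin{cor}\label{cor:curve}
Fix a connected Dynkin diagram. The groups of Theorem~\ref{thm:main} which
consist of one factor of this type are classified, up to isomorphism, by
the closed points of the Fargues-Fontaine curve of $C$ and one further
point, corresponding to the untilt $C$ itself.
\end{cor}

\begin{proof}
The closed points of the curve are the Frobenius classes of untilts of
characteristic zero~\cite{FF}. The result follows from
Theorem~\ref{thm:main} and Proposition~\ref{prop:local}.
\end{proof}

\end{document}
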